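\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\title[Fast approximation of partition functions]{Fast approximation of partition functions: Almost linear time under strong spatial mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}
\newtheorem*{hyp}{Hypothesis}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
We consider the cost of approximating the partition function of a spin system with strong spatial mixing on a graph of polynomial growth. For a permissive system on $n$ sites of $\Z^{D}$ we give a deterministic algorithm which finds $\log Z$ to within $\e$ in time $n\exp(O(\log^{1-1/D}(n/\e)))$. On a general graph of growth exponent $D$ the same holds with an extra factor $\log\log(n/\e)$ in the exponent. Counting is therefore possible in time $n^{1+o(1)}\e^{-o(1)}$. The dependence on $\e$ on $\Z^{D}$ is optimal under the Exponential Time Hypothesis. As a consequence, $b$ bits of the hard square entropy can be computed in time $\exp(O(\sqrt{b}))$.
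\end{abstract}

\maketitle

\section{Introduction}

In 1986 Jerrum, Valiant and Vazirani \cite{JVV} showed how to count approximately by drawing random samples, and this is still the standard way to estimate the partition function of a spin system. On a lattice with strong spatial mixing an approximate sample of $n$ spins costs $O(n\log n)$ \cite{DSVW}. However the reduction from counting to sampling \cite{SVV} draws about $n/\e^{2}$ samples to reach relative error $\e$, so that counting costs $\tilde{O}(n^{2}/\e^{2})$. There are also deterministic algorithms (\cite{Weitz}, \cite{Bar}, \cite{PR}, \cite{FGWWY}), whose running time is a power of $n/\e$ depending on the model.

Anand, Feng, Freifeld, Guo and Wang \cite{AFFGW} went below quadratic time throughout the regime of strong spatial mixing. Their randomized algorithm takes time $\tilde{O}(n^{2-c}/\e^{2})$ on planar graphs of quadratic growth, and time
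\[ \tilde{O}\big(n^{2}\e^{-2}2^{-c(\log n)^{1/D}}\big) \]
on graphs of growth exponent $D$. An exponent $2-c$ has since been obtained for further families of models \cite{CCLZ}. To our knowledge two questions have remained open, even on $\Z^{2}$. Does strong spatial mixing allow one to count in almost linear time, as it allows one to sample? And is a power of $1/\e$ necessary? In this paper we show that almost linear time suffices, with no randomness, and we determine the true dependence on $\e$.

We first fix some notation. Let $G=(V,E)$ be a graph with $n$ vertices and let $[q]=\set{1,\ldots,q}$. A \emph{spin system} on $G$ consists of weights $\phi_{x}:[q]\to[0,1]$ for $x\in V$ and $\phi_{xy}:[q]^{2}\to[0,1]$ for $xy\in E$. Its partition function is
\[ Z=\sum_{\sigma\in[q]^{V}}\ \prod_{x\in V}\phi_{x}(\sigma_{x})\prod_{xy\in E}\phi_{xy}(\sigma_{x},\sigma_{y}). \]
The weights may vary from place to place and may vanish. We take them to be rational numbers of at most $w$ bits. Our hypotheses are stated precisely in Section \ref{sec:prelim}. They say that balls of radius $r$ have $O(r^{D})$ vertices (\textbf{H1}), that a spin always has an allowed value (\textbf{H2}), and that the influence of a fixed spin decays exponentially with distance (\textbf{H3}). We write \textbf{H1}$'$ for the special case of \textbf{H1} in which $G$ is a finite range graph in $\Z^{D}$.

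Our method has parallels with Piraino's algorithm for Lyapunov exponents \cite{Pir}. There the data defining a transfer operator $\mathcal{L}$ are approximated by locally constant data, and the answer is read off from the Taylor coefficients of an analytic function. The rate of convergence rests on an estimate for approximation numbers, proved with a device which Piraino takes from Nakagawa \cite{Nak}. If $F$ has small rank and $\|\mathcal{L}-F\|\leq\delta$, then
\begin{equation}\label{eq:device}
\mathcal{L}^{m}-(\mathcal{L}-F)^{m}
\end{equation}
has rank at most $m\operatorname{rank}F$ and lies within $\delta^{m}$ of $\mathcal{L}^{m}$. Ranks add while errors multiply.

For counting, we replace the conditional probabilities of the Gibbs measure by locally constant ones. What is left over is a gas of rare defects, to which we give an activity $z$. Passing across a layer of the graph while allowing at most $k$ defects in that layer is an approximation of small rank, with error $O(z^{k+1})$. By the analogue of \eqref{eq:device}, using $m$ parallel layers improves the error to $O(z^{m(k+1)})$ at almost no cost. A set of $b$ vertices in dimension $D$ can be cut by about $b^{1/D}$ parallel layers, so to compute $b$ Taylor coefficients we need only keep track of about $b^{1-1/D}$ defects at a time. This leads to the following technical result.

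\begin{theorem}\label{thm:technical}
Assume \textbf{H1}, \textbf{H2} and \textbf{H3}. There are positive rational numbers $\gamma_{x}$ and functions $L_{x}$, analytic and bounded by $1$ on the disc $\abs{z}\leq2$, such that
\[ \log Z=\sum_{x\in V}\big(L_{x}(1)-\log\gamma_{x}\big). \]
After a preprocessing step which takes time $nw^{O(1)}$ and produces the numbers $\gamma_{x}$, the following hold for each $x\in V$ and $b\geq3$.
\begin{enumerate}
\item The Taylor coefficients of $L_{x}$ up to order $b$ can be computed exactly in time $w^{O(1)}\exp(O(b^{1-1/D}\log b))$.
\item Under \textbf{H1}$'$ the time is $w^{O(1)}\exp(O(b^{1-1/D}))$.
\end{enumerate}
\end{theorem}

Since the coefficients of $L_{x}$ decay geometrically, truncating the series gives our main result.

\begin{theorem}\label{thm:main}
Assume \textbf{H1}, \textbf{H2} and \textbf{H3}. Let $0<\e<1$ and put $b=\lceil\log_{2}(n/\e)\rceil+2$. A deterministic algorithm computes $\log Z$ to within $\e$ in time
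\[ n\,w^{O(1)}\exp\big(O(b^{1-1/D}\log b)\big). \]
Under \textbf{H1}$'$ the time is
\[ n\,w^{O(1)}\exp\big(O(b^{1-1/D})\big). \]
\end{theorem}

Both bounds are $n^{1+o(1)}\e^{-o(1)}w^{O(1)}$. The second is the best possible as a function of $\e$.

\begin{theorem}\label{thm:lower}
Let $D\geq2$ be an integer and assume the Exponential Time Hypothesis. There is a choice of the constants in \textbf{H1}$'$, \textbf{H2} and \textbf{H3} for which no deterministic algorithm computes $\log Z$ to within $\e$ in time
\[ n^{O(1)}\exp\big(o(\log^{1-1/D}(1/\e))\big). \]
This holds even when $G$ is a box in $\Z^{D}$ and $w=O(\log n)$.
\end{theorem}

Theorem \ref{thm:main} also applies to infinite systems. Under mixing assumptions, $b$ bits of the pressure of a translation invariant system on $\Z^{D}$ were known to be computable in time $\exp(O(b^{D-1}))$ \cite{MP}. The time $\exp(O(b))$ was obtained for hard-core and monomer-dimer models by Gamarnik and Katz \cite{GK}, and for the hard square entropy by Pavlov \cite{Pav}. We obtain $\exp(O(b^{1-1/D}))$ for every nearest neighbor system which satisfies our hypotheses.

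\begin{remark}
Several other ideas in the proof have a history. Olivieri and Picco \cite{OP} wrote a strongly mixing system as a small perturbation of a finitely dependent one. Section \ref{sec:measure} gives a different construction of such a representation, which needs no lattice structure. Truncating the logarithm of a zero-free polynomial is Barvinok's method \cite{Bar}, see also \cite{PR}, \cite{HPR}. Cutting along a sparse layer goes back to Baker \cite{Baker}. The closest work we know is that of Zbarsky \cite{Zba} and Nederlof \cite{Ned}, who use sparse cuts and inclusion-exclusion to count self-avoiding walks, and small patterns in planar graphs, in subexponential time. For the planar hard-core model in a zero-free region, Nederlof's theorem combined with Barvinok's method would give the right dependence on $\e$ up to logarithms in the exponent, with a polynomial dependence on $n$.
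\end{remark}

Section \ref{sec:prelim} contains the hypotheses. In Section \ref{sec:measure} we construct the locally constant approximation and the defect polynomials $P_{W}$, and in Section \ref{sec:layers} we compute their first coefficients. Theorems \ref{thm:technical} and \ref{thm:main} are proved in Section \ref{sec:log} and Theorem \ref{thm:lower} in Section \ref{sec:lower}. Section \ref{sec:example} treats the pressure and the hard square model. Three auxiliary lemmas are proved in the appendix (Section \ref{sec:appendix}).

\section{Preliminaries}\label{sec:prelim}

We write $B(x,r)$ for the closed ball in the graph metric of $G$, and $x\sim y$ when $xy\in E$.

\begin{hyp}
The graph satisfies \textbf{H1}, with constants $K\geq1$ and $D>1$, if $\abs{B(x,r)}\leq Kr^{D}$ for all $x\in V$ and $r\geq1$. It satisfies \textbf{H1}$'$ if in addition $D$ is an integer, $V$ is given as a subset of $\Z^{D}$, and $\|x-y\|_{\infty}\leq K$ whenever $x\sim y$.
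\end{hyp}

\begin{hyp}
The system satisfies \textbf{H2} (it is \emph{permissive}), with constant $0<\kappa\leq1$, if for all $x\in V$ and $\sigma\in[q]^{V}$
\[ \sum_{a\in[q]}\phi_{x}(a)\prod_{y\sim x}\phi_{xy}(a,\sigma_{y})\geq\kappa. \]
\end{hyp}

For $S\subseteq V$ and a configuration $\tau$ on $V\setminus S$, let $Z_{S}(\tau)$ be the sum, over the spins in $S$, of the product of the weights of all vertices in $S$ and all edges meeting $S$. Order $S$, assign each of these edges to its last endpoint in $S$, and sum out the spins from last to first. Since the weights are at most $1$, \textbf{H2} gives
\begin{equation}\label{eq:permissive}
\kappa^{\abs{S}}\leq Z_{S}(\tau)\leq q^{\abs{S}}.
\end{equation}

\begin{definition}
A \emph{pinning} is a configuration $\tau\in[q]^{\Lambda}$ on a set $\Lambda\subseteq V$. We put $Z(\tau)=Z_{V\setminus\Lambda}(\tau)$. Dividing the terms of this sum by $Z(\tau)$ gives a probability measure $\mu^{\tau}$ on the configurations extending $\tau$. Its marginal at $x$ is denoted $\mu^{\tau}_{x}$.
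\end{definition}

Weights inside $\Lambda$ are ignored, so $\tau$ need not obey the constraints of the system. Conditioning $\mu^{\tau}$ on the values of further spins gives the measure of the larger pinning.

\begin{hyp}
The system satisfies \textbf{H3} (\emph{strong spatial mixing}), with constants $C_{0},c_{0}>0$, if
\[ \|\mu^{\tau}_{x}-\mu^{\tau'}_{x}\|_{TV}\leq C_{0}e^{-c_{0}r} \]
whenever $r\geq0$, $\Lambda\subseteq V$, $x\notin\Lambda$, and $\tau,\tau'\in[q]^{\Lambda}$ agree on $\Lambda\cap B(x,r)$.
\end{hyp}

\begin{remark}
After rescaling the weights, \textbf{H2} and \textbf{H3} hold for the hard-core model below the uniqueness threshold of the regular tree \cite{Weitz}. They hold for the monomer-dimer model at every activity, viewed on the line graph \cite{BGKNT}. They also hold for the ferromagnetic Ising model on boxes of $\Z^{D}$, with arbitrary bounded fields, at every temperature above the critical one \cite{DSS}.
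\end{remark}

\begin{notation}
The parameters $q,K,D,\kappa,C_{0},c_{0}$ are fixed. The letter $C$ and all implied constants depend only on them. Running times refer to a random access machine whose words can hold the name, or the coordinates, of a vertex.
\end{notation}

For a pinning $\tau$ on $\Lambda$, a vertex $x\notin\Lambda$ and $a\in[q]$, define
\[ g(x,a\mid\tau)=\frac{Z(\tau\cup\set{x\mapsto a})}{Z(\tau)}>0. \]
Summing first over the other spins shows that
\begin{equation}\label{eq:marginal}
\mu^{\tau}_{x}(a)=g(x,a\mid\tau)\,\phi_{x}(a)\prod_{y\in\Lambda,\ y\sim x}\phi_{xy}(a,\tau_{y}).
\end{equation}
Given a total order on $V$, write $\sigma_{<x}$ for the restriction of $\sigma$ to the vertices before $x$. For \emph{every} $\sigma\in[q]^{V}$ we have the telescoping product
\begin{equation}\label{eq:chain}
\prod_{x\in V}g(x,\sigma_{x}\mid\sigma_{<x})=\frac{1}{Z}.
\end{equation}
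The next lemma, proved in the appendix, is the only place where \textbf{H3} is used.

\begin{lemma}\label{lem:ratio}
We always have $\abs{\log g(x,a\mid\tau)}\leq C$. If $r\geq2$, and $\tau,\tau'$ leave $x$ unpinned and pin the same vertices of $B(x,r)$ to the same values, then
\[ \abs{\log g(x,a\mid\tau)-\log g(x,a\mid\tau')}\leq Ce^{-c_{0}r}. \]
\end{lemma}

\section{The measure $\nu$ and the polynomials $P_{W}$}\label{sec:measure}

Let $\ell\geq2$ be an integer, to be fixed below. Color $V$ greedily with at most $\chi=\lceil K\ell^{D}\rceil$ colors, so that distinct vertices at distance at most $\ell$ receive different colors. Order $V$ by color, breaking ties arbitrarily. We call $y$ a \emph{parent} of $x$ if $y<x$ and $y\in B(x,\ell)$. A parent of $x$ has a strictly smaller color than $x$.

For $\sigma\in[q]^{V}$ let $\sigma^{x}$ be the pinning which equals $\sigma$ on the parents of $x$ and equals $1$ outside $B(x,\ell)$. Define
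\[ g_{x}(\sigma)=g(x,\sigma_{x}\mid\sigma^{x}),\qquad p_{x}(\sigma)=g_{x}(\sigma)\,\phi_{x}(\sigma_{x})\prod_{y<x,\ y\sim x}\phi_{xy}(\sigma_{x},\sigma_{y}). \]
Both depend only on the spins of $x$ and its parents. By \eqref{eq:marginal}, $p_{x}$ is a probability distribution in the variable $\sigma_{x}$. Hence
\[ \nu(\sigma)=\prod_{x\in V}p_{x}(\sigma) \]
is a probability measure, and we write $\E$ for its expectation. Put $\Pi(\sigma)=\prod_{x}g_{x}(\sigma)$. The weight of $\sigma$ in the spin system is exactly $\nu(\sigma)/\Pi(\sigma)$, so
\begin{equation}\label{eq:expectation}
Z=\E\big[\Pi^{-1}\big].
\end{equation}
The individual factors of $\Pi$ fluctuate, but their product hardly notices a change of one spin.

\begin{lemma}\label{lem:oscillation}
If $\sigma$ and $\sigma'$ differ only at $y$, then
\[ \abs{\log\Pi(\sigma)-\log\Pi(\sigma')}\leq C\ell^{D}e^{-c_{0}\ell}, \]
where $C$ does not depend on $\ell$.
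\end{lemma}
\begin{proof}
Let $\Delta_{x}=\log g(x,\sigma_{x}\mid\sigma_{<x})-\log g(x,\sigma'_{x}\mid\sigma'_{<x})$. By \eqref{eq:chain} we have $\sum_{x}\Delta_{x}=0$. Also $g_{x}(\sigma)=g_{x}(\sigma')$ unless $x\in B(y,\ell)$. Therefore
\[ \log\frac{\Pi(\sigma)}{\Pi(\sigma')}=\sum_{x\in B(y,\ell)}\Big(\log\frac{g_{x}(\sigma)}{g_{x}(\sigma')}-\Delta_{x}\Big)-\sum_{x\notin B(y,\ell)}\Delta_{x}. \]
The pinnings $\sigma^{x}$ and $\sigma_{<x}$ coincide inside $B(x,\ell)$, and likewise for $\sigma'$. By Lemma \ref{lem:ratio}, each term of the first sum is at most $Ce^{-c_{0}\ell}$ in modulus. If $x$ is at distance $r>\ell$ from $y$, the same lemma gives $\abs{\Delta_{x}}\leq Ce^{-c_{0}(r-1)}$, and $\Delta_{x}=0$ if $x$ lies in another component. Summing with \textbf{H1} gives the claim.
\end{proof}

Let $\sigma^{<y}$ and $\sigma^{\leq y}$ be the configurations which agree with $\sigma$ on the vertices $<y$, respectively $\leq y$, and equal $1$ elsewhere. Define the \emph{defect} at $y$ by
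\[ f_{y}(\sigma)=\frac{\Pi(\sigma^{<y})}{\Pi(\sigma^{\leq y})}-1=\prod_{x\in B(y,\ell)}\frac{g_{x}(\sigma^{<y})}{g_{x}(\sigma^{\leq y})}-1. \]
It depends only on the spins in $B(y,2\ell)$. For $W\subseteq V$ put
\[ P_{W}(z)=\E\prod_{x\in W}(1+zf_{x})=\sum_{S\subseteq W}z^{\abs{S}}\,\E f_{S},\qquad\text{where }f_{S}=\prod_{x\in S}f_{x}. \]
Let $\one$ be the configuration with all spins equal to $1$ and let $\gamma_{x}=g_{x}(\one)$. The product $\prod_{y}(1+f_{y})$ telescopes to $\Pi(\one)/\Pi$, so \eqref{eq:expectation} becomes
\begin{equation}\label{eq:factorization}
Z=P_{V}(1)\prod_{x\in V}\gamma_{x}^{-1}.
\end{equation}

Next we describe the independence properties of $\nu$. Call a set \emph{closed} if it contains the parents of all its elements. Unions of closed sets are closed. Let $A_{x}$ be the smallest closed set containing $B(x,2\ell)$, and put $A_{S}=\bigcup_{x\in S}A_{x}$. Since colors decrease along a chain of parents,
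\[ A_{x}\subseteq B(x,\rho),\qquad\text{where }\rho=(\chi+2)\ell. \]
Let $\Gamma$ be the graph on $V$ which joins distinct vertices at distance at most $2\rho$ in $G$, and put $K_{1}=K(2\rho)^{D}$. Then
\begin{equation}\label{eq:growth}
\abs{B_{\Gamma}(x,r)}\leq K_{1}r^{D}\quad(r\geq1),\qquad\abs{A_{x}}\leq K_{1}.
\end{equation}
We say that two sets are \emph{separated} if they are disjoint and no edge of $\Gamma$ joins them. In that case $A_{S}$ and $A_{S'}$ are disjoint, where $S$ and $S'$ are the two sets.

The number $K_{1}$ grows polynomially in $\ell$. By Lemma \ref{lem:oscillation} we may therefore fix $\ell$, depending only on the parameters, so that
\begin{equation}\label{eq:small}
\|f_{x}\|_{\infty}\leq\frac{1}{16K_{1}^{2}}\qquad\text{for all }x\in V.
\end{equation}
From now on $\ell$, $\rho$ and $K_{1}$ are constants. Each $g_{x}$, $p_{x}$ and $f_{x}$ is given by a table of $O(1)$ rational numbers of $O(w)$ bits. The coloring, these tables and the graph $\Gamma$ can be computed in time $nw^{O(1)}$. This is the preprocessing step of Theorem \ref{thm:technical}.

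For a configuration $\eta$ on a closed set $A$, let $\nu^{\eta}$ be the probability measure $\prod_{y\notin A}p_{y}$ on the configurations extending $\eta$, and let $\E^{\eta}$ be its expectation.

\begin{lemma}\label{lem:independence}
Let $\eta$ be a configuration on a closed set $A$.
\begin{enumerate}
\item If $A'$ is closed, the law of the spins in $A'\setminus A$ under $\nu^{\eta}$ is $\prod_{y\in A'\setminus A}p_{y}$. It depends on $\eta$ only through its restriction to $A\cap A'$. Given that these spins equal $\xi$, the conditional measure is $\nu^{\eta\cup\xi}$.
\item The spins in pairwise disjoint closed sets are independent under $\nu^{\eta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sum out the spins outside $A\cup A'$ from last to first. At each step the spin $\sigma_{y}$ appears only in $p_{y}$, because $A\cup A'$ is closed, and so the sum equals $1$. The remaining factors involve only spins in $A'$. This proves (1). For (2), apply (1) to the union of the closed sets and observe that the product splits.
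\end{proof}

\section{Sparse layers and finite rank approximation}\label{sec:layers}

The aim of this section is to compute $P_{W}$ modulo $z^{b+1}$ when $\abs{W}$ is polynomial in $b$. We will work recursively with the polynomials
\[ Y(U,\eta)=\E^{\eta}\prod_{x\in U}(1+zf_{x}), \]
where $U\subseteq W$ and $\eta$ is a configuration on a closed set $A\subseteq A_{W}$. Thus $P_{W}=Y(W,\emptyset)$. Put $\lambda(s)=1$ under \textbf{H1}$'$ and $\lambda(s)=\log s$ under \textbf{H1} alone. The geometric input is the following lemma, which is proved in the appendix.

\begin{lemma}\label{lem:separation}
There are constants $0<c_{1}<1$ and $s_{0}$ with the following property. Let $U\subseteq V$ have $s\geq s_{0}$ elements and let $M=\lfloor c_{1}s^{1/D}/\lambda(s)\rfloor$. Then $M\geq6$, and in time polynomial in $s$ one can find $h:U\to\Z$ such that
\begin{enumerate}
\item $\abs{h(x)-h(y)}\leq1$ whenever $x,y\in U$ are adjacent in $\Gamma$;
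\item each of the sets $\set{h\leq0}$ and $\set{h\geq M}$ has at least $c_{1}s$ elements.
\end{enumerate}
\end{lemma}

Fix such $U$ and $h$, and put
\[ m=\lfloor M/6\rfloor,\qquad k=\lfloor b/m\rfloor. \]
There are at least $2m$ even integers strictly between $0$ and $M$, and fewer than $m$ level sets of $h$ have more than $s/m$ elements. So we can choose even integers $0<h_{1}<\cdots<h_{m}<M$ for which the \emph{layers}
\[ X_{j}=\set{x\in U:h(x)=h_{j}} \]
satisfy $\abs{X_{j}}\leq s/m$. Put $h_{0}=-\infty$ and $h_{m+1}=+\infty$. For $0\leq i<j\leq m+1$ with $(i,j)\neq(0,m+1)$ define the \emph{slab}
\[ U_{ij}=\set{x\in U:h_{i}<h(x)<h_{j}}. \]
Every slab misses one of the two sets in Lemma \ref{lem:separation}(2), hence
\begin{equation}\label{eq:shrink}
\abs{U_{ij}}\leq(1-c_{1})s.
\end{equation}

\begin{definition}
For $1\leq j\leq m$, a \emph{state} of layer $j$ is a pair $\alpha=(S,\xi)$, where $S\subseteq X_{j}$ has at most $k$ elements and $\xi$ is a configuration on $A_{S}$ which agrees with $\eta$ on $A\cap A_{S}$. The indices $0$ and $m+1$ have the single state $(\emptyset,\emptyset)$. Let $\Omega_{j}$ be the diagonal matrix, indexed by the states of layer $j$, with entries
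\[ \Omega_{j}(\alpha,\alpha)=z^{\abs{S}}f_{S}(\xi)\prod_{y\in A_{S}\setminus A}p_{y}(\xi). \]
For a state $\alpha=(S,\xi)$ of layer $i$ and a state $\alpha'=(S',\xi')$ of layer $j$, define the \emph{transfer matrix} of the slab $U_{ij}$ by
\[ T_{ij}(\alpha,\alpha')=Y(U_{ij},\eta\cup\xi\cup\xi'). \]
\end{definition}

Distinct layers are separated, so $A_{S}$ and $A_{S'}$ are disjoint and the last definition makes sense. The next proposition is our version of \eqref{eq:device}.

\begin{proposition}\label{prop:identity}
Define row vectors $v_{1},\ldots,v_{m}$ by
\[ v_{j}=\Big(T_{0j}-\sum_{1\leq i<j}v_{i}T_{ij}\Big)\Omega_{j}. \]
Then
\[ Y(U,\eta)\equiv\sum_{j=1}^{m}v_{j}T_{j,m+1}\pmod{z^{b+1}}. \]
\end{proposition}
\begin{proof}
For $S\subseteq U$ let $F_{j}(S)$ be $1$ if $\abs{S\cap X_{j}}\leq k$ and $0$ otherwise. If $\prod_{j}(1-F_{j}(S))\neq0$, then $\abs{S}\geq m(k+1)>b$. Therefore, modulo $z^{b+1}$,
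\begin{align*}
Y(U,\eta)&\equiv\sum_{S\subseteq U}\Big(1-\prod_{j=1}^{m}(1-F_{j}(S))\Big)z^{\abs{S}}\,\E^{\eta}f_{S}\\
&=\sum_{\emptyset\neq J\subseteq\set{1,\ldots,m}}(-1)^{\abs{J}+1}Y_{J},
\end{align*}
where
\[ Y_{J}=\sum_{S\subseteq U}z^{\abs{S}}\,\E^{\eta}f_{S}\prod_{j\in J}F_{j}(S). \]
Let $J=\set{j_{1}<\cdots<j_{r}}$, and put $j_{0}=0$ and $j_{r+1}=m+1$. The layers $X_{j_{t}}$ and the slabs $U^{t}=U_{j_{t}j_{t+1}}$ partition $U$, and only the intersections of $S$ with these layers are constrained. Thus
\[ Y_{J}=\sum_{\substack{S_{t}\subseteq X_{j_{t}},\ \abs{S_{t}}\leq k\\ t=1,\ldots,r}}\E^{\eta}\Big[\prod_{t=1}^{r}z^{\abs{S_{t}}}f_{S_{t}}\prod_{t=0}^{r}\prod_{x\in U^{t}}(1+zf_{x})\Big]. \]
Condition on the spins $\xi_{1},\ldots,\xi_{r}$ in the disjoint closed sets $A_{S_{1}},\ldots,A_{S_{r}}$. By Lemma \ref{lem:independence}(1), the probability of these values, multiplied by $\prod_{t}z^{\abs{S_{t}}}f_{S_{t}}$, is the product of the corresponding entries of $\Omega_{j_{1}},\ldots,\Omega_{j_{r}}$.

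The slabs $U^{t}$ are pairwise separated, so by Lemma \ref{lem:independence}(2) their contributions are conditionally independent. Moreover $U^{t}$ is separated from every layer of $J$ other than $X_{j_{t}}$ and $X_{j_{t+1}}$. Its conditional expectation is therefore $Y(U^{t},\eta\cup\xi_{t}\cup\xi_{t+1})$, where $\xi_{0}=\xi_{r+1}=\emptyset$. We conclude that
\[ Y_{J}=T_{0j_{1}}\Omega_{j_{1}}T_{j_{1}j_{2}}\Omega_{j_{2}}\cdots\Omega_{j_{r}}T_{j_{r},m+1}. \]
By induction on $j$, the vector $v_{j}$ is the sum of $(-1)^{r+1}T_{0j_{1}}\Omega_{j_{1}}\cdots\Omega_{j_{r}}$ over the sets $J$ whose largest element is $j$. The proposition follows.
\end{proof}

It remains to bound the sizes of these matrices. Define
\[ \psi(t)=\begin{cases}t^{1-1/D}&0<t\leq1,\\ t^{-1/D}(1+\log t)&t>1.\end{cases} \]

\begin{lemma}\label{lem:rank}
Each layer has at most $\exp\big(C\lambda(s)\,b^{1-1/D}\psi(s/b)\big)$ states.
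\end{lemma}
\begin{proof}
Let $u=q^{K_{1}}$. By \eqref{eq:growth}, for any $0<\theta\leq1$ the number of states is at most
\[ \sum_{i\leq k}\binom{\abs{X_{j}}}{i}u^{i}\leq\theta^{-k}(1+\theta u)^{\abs{X_{j}}}\leq\exp\Big(\frac{b\log(1/\theta)+\theta us}{m}\Big). \]
Take $\theta=\min(1,b/s)$ and use $m\geq s^{1/D}/(C\lambda(s))$.
\end{proof}

\begin{theorem}\label{thm:coefficients}
Let $b\geq3$ and $\abs{W}\leq K_{1}b^{D}$. Then $P_{W}$ modulo $z^{b+1}$ can be computed exactly in time $w^{O(1)}\exp(O(\lambda(b)\,b^{1-1/D}))$.
\end{theorem}
\begin{proof}
We compute $Y(U,\eta)$ modulo $z^{b+1}$ by recursion, starting from $(W,\emptyset)$. If $\abs{U}<s_{0}$ we sum directly over the $O(1)$ spins in $A_{U}\setminus A$. Otherwise we choose layers as above, compute every entry of every $T_{ij}$ by a recursive call, and apply Proposition \ref{prop:identity}.

By Lemma \ref{lem:rank}, and since $\lambda(s)\leq C\lambda(b)$, a call with $\abs{U}=s$ makes at most
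\[ (m+2)^{2}\exp\big(C\lambda(b)\,b^{1-1/D}\psi(s/b)\big) \]
further calls. The number of other operations it performs is at most $b^{O(1)}$ times this bound.

Consider a branch of the recursion tree, with set sizes $s_{1}>s_{2}>\cdots$. By \eqref{eq:shrink} the branch has length $O(\log b)$, and each dyadic interval contains $O(1)$ of the numbers $s_{i}/b$. Because $D>1$, the function $\psi$ decays like a power at both $0$ and $\infty$. Hence
\[ \sum_{i}\psi(s_{i}/b)\leq C. \]
The number of leaves of a tree is at most the maximum, over its branches, of the product of the branching numbers along the branch. So the total number of operations is at most
\[ \exp\big(C\log^{2}b+C\lambda(b)\,b^{1-1/D}\big)=\exp\big(O(\lambda(b)\,b^{1-1/D})\big). \]

Finally, only $O(\abs{W})$ table entries are involved, each of $O(w)$ bits. Every coefficient which occurs is a signed sum of $e^{O(\abs{W})}$ products of $O(\abs{W})$ such entries. It therefore has $(wb)^{O(1)}$ bits, and each arithmetic operation takes time $(wb)^{O(1)}$.
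\end{proof}

\section{The logarithm and a formula for the partition function}\label{sec:log}

We now reduce the computation of $P_{V}(1)$ to Theorem \ref{thm:coefficients}. For $x\notin W$ define the rational function
\[ R_{x,W}=P_{W\cup\set{x}}/P_{W}, \]
which equals $1$ at $z=0$. Let $N[S]$ consist of $S$ and its neighbors in $\Gamma$. In the expansion of $P_{W\cup\set{x}}$, group the subsets containing $x$ according to the $\Gamma$-connected component $S$ of $x$. By Lemma \ref{lem:independence}(2),
\[ P_{W\cup\set{x}}=P_{W}+\sum_{S}z^{\abs{S}}\,\E f_{S}\;P_{W\setminus N[S]}, \]
where $S$ runs over the $\Gamma$-connected subsets of $W\cup\set{x}$ containing $x$. Divide by $P_{W}$, and remove the vertices of $W\cap N[S]$ one at a time. This gives
\begin{equation}\label{eq:recursion}
R_{x,W}=1+\sum_{S}z^{\abs{S}}\,\E f_{S}\prod_{y\in W\cap N[S]}R_{y,W(S,y)}^{-1},
\end{equation}
with $W(S,y)=W\setminus\set{y'\in N[S]:y'\geq y}$. The first part of the next lemma is a standard induction in the style of Dobrushin \cite{Dob}.

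\begin{lemma}\label{lem:zerofree}
Let $x\notin W$.
\begin{enumerate}
\item On the disc $\abs{z}\leq2$ we have $P_{W}\neq0$ and $\abs{R_{x,W}-1}\leq1/(2K_{1})$.
\item If $x\notin W'$, and $W$ and $W'$ have the same intersection with $B_{\Gamma}(x,b)$, then $R_{x,W}\equiv R_{x,W'}$ modulo $z^{b+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use induction on $\abs{W}$. Since $P_{\emptyset}=1$, the induction hypothesis shows that $P_{W}$ is a product of nonzero ratios. The product in \eqref{eq:recursion} has at most $K_{1}\abs{S}$ factors, each involving a set smaller than $W$. Its modulus is thus at most
\[ \big(1-1/(2K_{1})\big)^{-K_{1}\abs{S}}\leq2^{\abs{S}}. \]
A connected set of size $s$ containing $x$ is the range of a walk of length $2(s-1)$ from $x$, so there are at most $K_{1}^{2s-2}$ of them. By \eqref{eq:small},
\[ \abs{R_{x,W}-1}\leq\sum_{s\geq1}K_{1}^{2s-2}\Big(\frac{2\cdot2}{16K_{1}^{2}}\Big)^{s}=\frac{1}{3K_{1}^{2}}\leq\frac{1}{2K_{1}}. \]

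(2) We use induction on $b$, the case $b=0$ being clear. Only sets with $s=\abs{S}\leq b$ matter in \eqref{eq:recursion}. For these $N[S]\subseteq B_{\Gamma}(x,s)$, so the same $S$ and $y$ occur for $W$ and for $W'$. The sets $W(S,y)$ and $W'(S,y)$ agree on $B_{\Gamma}(y,b-s)\subseteq B_{\Gamma}(x,b)$. By induction the corresponding factors agree modulo $z^{b-s+1}$, which suffices because they are multiplied by $z^{s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical}]
Let $V_{x}=\set{y\in V:y<x}$ and let $L_{x}$ be the principal logarithm of $R_{x,V_{x}}$. By Lemma \ref{lem:zerofree}(1), $L_{x}$ is analytic and bounded by $\log2$ on the disc $\abs{z}\leq2$, and it is real at $z=1$. Since $P_{V}=\prod_{x}R_{x,V_{x}}$, the formula for $\log Z$ follows from \eqref{eq:factorization}.

Put $W=V_{x}\cap B_{\Gamma}(x,b)$. By Lemma \ref{lem:zerofree}(2),
\[ L_{x}\equiv\log P_{W\cup\set{x}}-\log P_{W}\pmod{z^{b+1}}. \]
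By \eqref{eq:growth} both sets have at most $K_{1}b^{D}$ elements, so Theorem \ref{thm:coefficients} computes both polynomials modulo $z^{b+1}$. Taking their formal logarithms costs $(wb)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Cauchy's estimate the $j$th Taylor coefficient of $L_{x}$ has modulus at most $2^{-j}$. Hence the sum of the coefficients up to order $b$ is within $2^{-b}$ of $L_{x}(1)$. For each $x$ we compute this sum by Theorem \ref{thm:technical} and round it to $b$ binary places. We also compute $\log\gamma_{x}$ to within $2^{-b}$. Summing over $x$ gives $\log Z$ with error at most $3n2^{-b}<\e$, within the stated time.
\end{proof}

\section{A lower bound}\label{sec:lower}

We use the Exponential Time Hypothesis in the following form, which is equivalent to the usual one by the sparsification lemma \cite{IPZ}: satisfiability of $3$-CNF formulas with $s$ clauses cannot be decided in time $2^{o(s)}$. Embedding formulas in a grid by routing wires is a familiar technique, see for example \cite{dB}. The version we need is proved in the appendix.

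\begin{lemma}\label{lem:encoding}
Let $D\geq2$ be an integer and $q=2^{2D-1}$. Given a $3$-CNF formula with $s$ clauses, one can construct in polynomial time a box in $\Z^{D}$ with $n=O(s^{D/(D-1)})$ vertices, and a relation on $[q]$ for each of its nearest neighbor edges, with the following property. The formula is satisfiable if and only if some configuration obeys all the relations.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take the box given by Lemma \ref{lem:encoding}. For $0\leq\theta\leq1$ give every vertex the weight $1$, and give every edge the weight $1$ if its relation is obeyed and $1-\theta$ otherwise. The partition function $Z_{\theta}$ is a polynomial in $\theta$ of degree at most $M=Dn$. We have $Z_{\theta}\leq q^{n}$, and $Z_{1}$ is the number of configurations obeying all the relations.

Suppose that $\theta\leq\theta_{0}=1/(8D^{2})$. Then \textbf{H2} holds with $\kappa=1/2$. We check \textbf{H3} by Dobrushin's argument. Given its neighbors, a spin takes each value with probability at least $(1-\theta)^{2D}/q$. Any two such conditional distributions are therefore within total variation distance $2D\theta\leq1/(4D)$. Couple the heat bath dynamics for two pinnings $\tau,\tau'$ optimally at each update. A stationary distribution of the coupled chain is a coupling of $\mu^{\tau}$ and $\mu^{\tau'}$, and its disagreement probabilities satisfy
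\[ d_{x}\leq\frac{1}{4D}\sum_{y\sim x}d_{y}\leq\frac12\max_{y\sim x}d_{y} \]
at every unpinned $x$. If the pinnings agree on $B(x,r)$, iteration gives $d_{x}\leq2^{-r}$. So \textbf{H3} holds with $C_{0}=1$ and $c_{0}=\log2$.

Put $\theta_{j}'=j\theta_{0}/M$ for $0\leq j\leq M$. These numbers have $O(\log n)$ bits. Lagrange interpolation gives $Z_{1}=\sum_{j}a_{j}Z_{\theta_{j}'}$, where
\[ \sum_{j=0}^{M}\abs{a_{j}}\leq\sum_{j=0}^{M}\frac{(M/\theta_{0})^{M}}{j!\,(M-j)!}\leq(2e/\theta_{0})^{M}. \]
Thus if each $\log Z_{\theta_{j}'}$ is known to within $\e=e^{-Cn}$, with $C$ large, we obtain the integer $Z_{1}$ with error less than $1/2$. An algorithm as in the statement would then decide satisfiability in time $n^{O(1)}\exp(o(n^{1-1/D}))=2^{o(s)}$.
\end{proof}

\section{An Example}\label{sec:example}

Consider a translation invariant nearest neighbor system on $\Z^{D}$, $D\geq2$, with rational weights. Let $Z_{N}$ be its partition function on the box $V_{N}=[-N,N]^{D}\cap\Z^{D}$. The \emph{pressure} is $p=\lim_{N}\abs{V_{N}}^{-1}\log Z_{N}$. The representation of $p$ in the following proof is of the kind introduced in \cite{GK} and developed in \cite{MP}.

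\begin{corollary}\label{cor:pressure}
Suppose that the systems on the boxes $V_{N}$ satisfy \textbf{H2} and \textbf{H3} with constants independent of $N$. Then $p$ can be computed to within $2^{-b}$ in time $\exp(O(b^{1-1/D}))$.
\end{corollary}
\begin{proof}
Order $V_{N}$ lexicographically and apply \eqref{eq:chain} to $\sigma=\one$. This gives
\[ \log Z_{N}=-\sum_{x}\log g(x,1\mid\one_{<x}). \]
Fix $r\geq2$. For $x$ at distance more than $r$ from the boundary, enlarge $\one_{<x}$ by also pinning every vertex outside $B(x,r)$ to $1$. The resulting value $g^{(r)}$ of the ratio does not depend on $x$ or $N$. By Lemma \ref{lem:ratio} this changes the term of $x$ by at most $Ce^{-c_{0}r}$, and the terms near the boundary are bounded. Letting $N\to\infty$, we get
\[ \abs{p+\log g^{(r)}}\leq Ce^{-c_{0}r}. \]
We take $r=O(b)$ large enough that this is at most $2^{-b-1}$.

The number $g^{(r)}$ is a ratio of two pinned partition functions on $V_{r+1}$, which has $O(b^{D})$ vertices. Given a pinning $\tau$ on $\Lambda$, absorb the weight of each edge from $\Lambda$ to an unpinned vertex into the weight of that vertex. Then replace the weights of the vertices in $\Lambda$, and of the edges meeting $\Lambda$, by $1$. The new system lives on the same graph, satisfies the same hypotheses, and has partition function $q^{\abs{\Lambda}}Z(\tau)$. Apply Theorem \ref{thm:main} twice with $\e=2^{-b-2}$.
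\end{proof}

In the \emph{hard square model} each site of $\Z^{2}$ is empty or occupied, adjacent sites cannot both be occupied, and all other weights equal $1$. The pressure is the hard square entropy. Hypothesis \textbf{H2} holds with $\kappa=1$, since a site can always be empty. Weitz \cite{Weitz} proved strong spatial mixing, at a uniform exponential rate, for the hard-core model on all graphs of maximum degree $4$ at any fixed activity below $27/16$. Pinning a site to be occupied has the same effect on the other sites as pinning it and its free neighbors to be empty, so his theorem gives \textbf{H3} for arbitrary pinnings. We conclude the following.

\begin{corollary}
The hard square entropy can be computed to within $2^{-b}$ in time $\exp(O(\sqrt{b}))$.
\end{corollary}

In other words, time $t$ yields on the order of $\log^{2}t$ certified digits, where the bounds of \cite{GK} and \cite{Pav} yield on the order of $\log t$. This is an asymptotic statement. The constants in Section \ref{sec:measure} are very large, and we do not suggest that the algorithm competes in practice with Baxter's corner transfer matrix computations \cite{Bax}. Also, Theorem \ref{thm:lower} concerns inputs with varying weights, and gives no lower bound for the computation of this single constant.

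\section{Appendix}\label{sec:appendix}

Here we give the three proofs which were deferred.

\begin{proof}[Proof of Lemma \ref{lem:ratio}]
Let $\Lambda$ be the domain of $\tau$ and put $S=B(x,1)\setminus\Lambda$, so that $x\in S$ and $\abs{S}\leq K$. Let $\sigma$ run over the configurations on $V\setminus S$ which extend $\tau$. Let $Q(\sigma)$ be the product of the weights of the vertices outside $\Lambda\cup S$, and of the edges which neither meet $S$ nor lie inside $\Lambda$. Every neighbor of $x$ lies in $S$ or in $\Lambda$, so
\begin{align*}
Z(\tau)&=\sum_{\sigma}Q(\sigma)Z_{S}(\sigma),\\
Z(\tau\cup\set{x\mapsto a})&=\sum_{\sigma}Q(\sigma)Z_{S\setminus\set{x}}(\sigma\cup\set{x\mapsto a}).
\end{align*}
Hence $g(x,a\mid\tau)$ is the expectation under $\mu^{\tau}$ of
\[ \Phi(\sigma)=\frac{Z_{S\setminus\set{x}}(\sigma\cup\set{x\mapsto a})}{Z_{S}(\sigma)}. \]
By \eqref{eq:permissive} we have $(\kappa/q)^{K}\leq\Phi\leq(q/\kappa)^{K}$, which proves the first claim.

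The function $\Phi$ depends only on the spins in $B(x,2)$, and it is the same for $\tau$ and $\tau'$. So it suffices to show that the laws of these spins under $\mu^{\tau}$ and $\mu^{\tau'}$ are within total variation distance $Ce^{-c_{0}r}$. Conditioning on all the spins outside $B(x,r)$ writes both measures as mixtures. We may therefore assume that $\tau$ and $\tau'$ have the same domain and agree inside $B(x,r)$.

Reveal the unpinned spins of $B(x,2)$ one at a time, coupling them optimally. As long as the revealed values agree, the two enlarged pinnings agree on $B(y,r-2)$, where $y$ is the next vertex. By \textbf{H3} the next step fails with probability at most $C_{0}e^{-c_{0}(r-2)}$. There are at most $K2^{D}$ steps, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:separation}]
Assume first \textbf{H1}$'$. We use a quantile argument, as in geometric separator theorems \cite{SW}. For each coordinate $i$ let $a_{i}$ and $a_{i}'$ be the $\lceil s/(4D)\rceil$th smallest and largest values of $x_{i}$ on $U$, counted with multiplicity. Fewer than $s/(4D)$ points have $x_{i}<a_{i}$, and the same holds for $x_{i}>a_{i}'$. Thus the box $\prod_{i}[a_{i},a_{i}']$ contains at least $s/2$ points of $U$, and for some $i$
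\[ a_{i}'-a_{i}+1\geq(s/2)^{1/D}. \]
Vertices adjacent in $\Gamma$ differ by at most $2\rho K$ in each coordinate. Hence
\[ h(x)=\Big\lceil\frac{x_{i}-a_{i}}{2\rho K}\Big\rceil \]
satisfies (1). At least $s/(4D)$ points have $h\leq0$, and at least $s/(4D)$ points have $h\geq(a_{i}'-a_{i})/(2\rho K)$. This gives (2) when $c_{1}$ is small and $s_{0}$ is large.

Now assume only \textbf{H1}. We use ball growing, as in \cite{Awe}. Balls and distances refer to the subgraph of $\Gamma$ induced on $U$. By \eqref{eq:growth} we can choose $c_{1}\leq1/8$ so small, and then $s_{0}$ so large, that every ball of radius $M\log_{2}s$ has at most $s/8$ elements.

Start with $U'=U$. While $U'$ is nonempty, pick $v\in U'$ and take the least integer $i\geq0$ such that
\[ \abs{B(v,(i+1)M)\cap U'}\leq2\abs{B(v,iM)\cap U'}. \]
Then $i\leq\log_{2}s$. Declare $B(v,iM)\cap U'$ to be a cluster, and delete $B(v,(i+1)M)$ from $U'$.

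At each step at least half of the deleted vertices belong to the new cluster, so in the end the clusters contain at least $s/2$ vertices. Each cluster has at most $s/8$ vertices, and distinct clusters are at distance greater than $M$. Choose a union $U_{0}$ of clusters with $s/8\leq\abs{U_{0}}\leq s/4$, and let $h(x)$ be the minimum of $M$ and the distance from $x$ to $U_{0}$. Then (1) holds. Moreover $h=0$ on $U_{0}$, and $h=M$ on the other clusters, which contain at least $s/4$ vertices.

In both cases $M\geq6$ once $s_{0}$ is large, and the construction takes polynomial time.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:encoding}]
We may assume that every clause has exactly three literals. Let $L=\lceil(3s)^{1/(D-1)}\rceil$, let $Q$ be the grid $\set{1,\ldots,L}^{D-1}$, and fix a Hamiltonian path in $Q$. Make one token for each occurrence of a variable, and add dummy tokens until there are $\abs{Q}$ in all. Consider two arrangements of the tokens along the path. In the first, the occurrences of each variable are consecutive. In the second, the three occurrences in each clause are consecutive.

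Any permutation of $Q$ is a product of $T=O(L)$ rounds of disjoint transpositions of adjacent sites, and the rounds can be found in polynomial time \cite{ACG}. Apply this to the permutation which takes the first arrangement to the second. Our box is $Q\times\set{0,\ldots,T}$, which has $O(L^{D})=O(s^{D/(D-1)})$ vertices.

The spin at $(x,t)$ consists of a main bit, together with a copy of the main bit of each of its at most $2(D-1)$ neighbors in the slice $Q\times\set{t}$. We impose the following relations.
\begin{enumerate}
\item An edge within a slice requires that the copies held by its endpoints of each other's main bits are correct.
\item The edge from $(x,t)$ to $(x,t+1)$ requires that the main bit at $(x,t+1)$ equals the main bit at $(x',t)$, where $x'$ is the site whose token moves to $x$ in round $t+1$. This bit is part of the spin at $(x,t)$.
\item In slice $0$, consecutive occurrences of the same variable have equal main bits.
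\item In slice $T$, the three bits of each clause, read as values of its variables, satisfy the clause. All three are part of the spin of the middle vertex, so this condition can be added to the relation of an edge at that vertex.
\end{enumerate}
Relations (1) and (2) say that each token carries one bit unchanged from slice $0$ to slice $T$. Relations (3) and (4) say that these bits form a satisfying assignment.
\end{proof}

\end{document}
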